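\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}
\newcommand{\ev}[2]{\langle #1|#2|#1\rangle}
\newcommand{\F}{\mathbb{F}}
\newcommand{\X}{\mathcal{X}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\op}{op}
\DeclareMathOperator{\Enc}{Enc}
\DeclareMathOperator{\Dec}{Dec}
\newcommand{\divider}{\noindent\rule{\textwidth}{0.2mm}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{\Large\bf PSPACE has two-message proof systems\\ using any two noncommuting qubit states}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study two-message interactive proof systems whose only quantum message is the
verifier's question, a string of unentangled qubits. The answer is classical, and
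the verifier never stores, measures, or entangles a qubit. We prove that every
language in PSPACE has such a proof system, with perfect completeness and
exponentially small soundness error, in which the question consists of uniformly
random BB84 states. If exponentially small two-sided error is allowed, the four
BB84 states can be replaced by any two fixed qubit states, pure or mixed, that do
not commute. Two commuting states yield only languages in AM, so noncommutativity
is both necessary and sufficient unless $\mathrm{AM}=\mathrm{PSPACE}$.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Some of the clearest advantages of quantum information need very little quantum
equipment. Bennett and Brassard \cite{BB84} distribute a secret key using a sender
who only prepares the states $\ket0,\ket1,\ket+,\ket-$, now called BB84 states.
Bennett \cite{B92} observed that any two nonorthogonal states will do. Broadbent
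and Islam \cite{BI20} use BB84 states to let a receiver prove that it has deleted
information. This paper shows that equipment of the same kind lets an otherwise
classical verifier check any PSPACE statement with one question and one answer.

In an interactive proof system \cite{GMR89,Babai85}, a polynomial-time verifier
questions an unbounded prover in order to decide whether an input belongs to a
language. With polynomially many classical messages one obtains exactly PSPACE
\cite{LFKN92,Shamir92}. With a constant number one obtains only AM
\cite{Babai85,GS89}, which lies in the second level of the polynomial hierarchy.

Watrous \cite{Watrous99} introduced quantum interactive proof systems and proved
that PSPACE has such systems with three messages (two rounds, in his terminology).
Three messages were later shown to suffice for every quantum interactive proof
system \cite{KW00}, even when the verifier sends only one random bit \cite{MW05},
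and the resulting class was shown to equal PSPACE \cite{JJUW11}. The two-message
case was settled very recently by Liu \cite{Liu26}, who proved that it too gives
PSPACE, with perfect completeness. His verifier sends halves of EPR pairs, keeps
the other halves until the prover's quantum reply arrives, and then applies a
reversible circuit and a swap test to these qubits. Teleportation can make the
reply classical (see \cite{KLN19,Liu26}), but the verifier still needs
entanglement, quantum memory, and a polynomial-size coherent computation.

Our first result removes all three requirements.

\begin{theorem}
\label{thm:bb84}
Every language in PSPACE has a two-message proof system in which the verifier sends
independent, uniformly random BB84 states, receives a classical string, and decides
by a deterministic classical computation. The system has perfect completeness and
exponentially small soundness error.
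\end{theorem}

A random BB84 state can be prepared by measuring half of an EPR pair, so this
theorem implies the two-message, EPR-pair characterization of PSPACE just mentioned.
The model itself was considered by Morimae \cite{Morimae20}, who showed that QMA can
be verified from one classical message if the prover is given random BB84 states
whose descriptions the verifier knows.

Our second result determines which pairs of qubit states have the same power.

\begin{theorem}
\label{thm:two}
Let $\rho_0,\rho_1$ be one-qubit density matrices with polynomial-time computable
entries. Consider bounded-error two-message proof systems in which a classical
verifier sends a tensor product of copies of $\rho_0$ and $\rho_1$ and receives a
classical string. If $\rho_0\rho_1\neq\rho_1\rho_0$, the languages having such
systems are exactly those in PSPACE, and the error can be made exponentially small.
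If $\rho_0\rho_1=\rho_1\rho_0$, all such languages are in AM.
\end{theorem}

For example, the verifier may use any two distinct nonorthogonal pure states. It may
also use $\ket0$ and $\ket+$ subjected to depolarizing noise of any known, fixed
strength short of total, even if the noise is strong enough to destroy all
entanglement. In both theorems the honest prover measures in a basis of product
states.

The method is easiest to explain through an attempt that fails. Suppose that certain
subcubes of $\{0,1\}^\ell$ are designated as \emph{tiles}, and the prover asserts that
the cube can be partitioned into tiles. A classical verifier might send a random point
and ask for the tile containing it. This shows only that the tiles cover the cube,
because nothing stops the prover from using tiles that overlap. With BB84 states the
idea works. Placing $\ket+$ or $\ket-$ at the free coordinates of each tile turns a
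partition into an orthonormal basis. The prover measures in this basis and reports
the outcome, and the verifier rejects if the reported state is orthogonal to the one
it sent. To pass, the prover must give up its knowledge of the free coordinates. This
forces its tiles, suitably weighted, to cover almost every point almost exactly once.
Bases of this kind generalize the domino states of Bennett et al.\ \cite{BDF+99}, and
the test resembles a certificate of deletion \cite{BI20}.

We then express the classical protocol for PSPACE as a tiling problem. For each
sequence of challenges, the cube contains a chain of ``rooms'' joined by ``doors.''
A parity argument, as for the mutilated chessboard, forces a tiling to trace a path
through the rooms, and this path spells out a transcript. The $j$th door is free in
the $j$th challenge, so the $j$th response cannot depend on that challenge.

With only two states, the verifier cannot test the prover by orthogonality, and the
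prover cannot read the challenges without error. We replace the orthogonality test by
a score that only the intended measurement outcomes can maximize. We also protect each
challenge by a code of logarithmic length. This is long enough for the prover to read
the challenge, and short enough for the verifier to check that it was deleted.

Three ingredients of our reduction already appear in Liu's \cite{Liu26}: running the
classical protocol with constant degree over a field of polynomial size, examining one
step of it at a time, and tying the steps together by requiring a distribution to be
uniform. The subcube construction and the two tests are the new ingredients. Our proofs
do not rely on his theorem.

Section~\ref{sec:def} defines the model. Section~\ref{sec:bb84} proves
Theorem~\ref{thm:bb84}, and Section~\ref{sec:two} proves Theorem~\ref{thm:two}.
Section~\ref{sec:end} lists some questions that remain.

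\section{Definition of prepare-and-send proof systems}
\label{sec:def}

A \emph{source} is a finite, labeled set of one-qubit density matrices whose entries
can be computed to $t$ bits in time polynomial in $t$. A \emph{verifier} for the source
is a classical probabilistic polynomial-time machine. On input $x$ it chooses a string
$s$ of $\ell$ labels, where $\ell$ depends only on $x$, and the state
$\rho_s=\rho_{s_1}\otimes\cdots\otimes\rho_{s_\ell}$ is delivered to the prover. The
verifier then receives a string $a$ of a prescribed length. It accepts or rejects on
the basis of $x$, $a$, and its coin tosses.

A \emph{prover} assigns to each input an arbitrary measurement $\{M_a\}$ on $\ell$
qubits, so $M_a\succeq0$ and $\sum_aM_a=I$. Here $A\preceq B$ means that $B-A$ is
positive semidefinite. For a fixed input, define
\[
\Omega=\E[\rho_s],\qquad
W_a=\E\big[\mathbf 1[\text{the verifier accepts }a]\,\rho_s\big],
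\]
where the expectations are over the verifier's coins. The probability of acceptance is
then
\begin{equation}
\label{eq:accept}
\sum_a\Tr(M_aW_a).
\end{equation}

A verifier is a proof system for a language $L$ with error $\epsilon$ if the following
two conditions hold.
\begin{enumerate}
\item For $x\in L$, some prover is accepted with probability at least $1-\epsilon$.
\item For $x\notin L$, every prover is accepted with probability at most $\epsilon$.
\end{enumerate}
Bounded error means $\epsilon=1/3$. Completeness is \emph{perfect} if the probability in
the first condition is 1.

We make three remarks on this definition. First, the prover receives $\rho_s$ and nothing
else. In particular, it does not hold a purification of a mixed source state. Second, up
to an exponentially small error in preparing the states, these systems are two-message
quantum interactive proof systems. Their languages therefore lie in PSPACE \cite{JUW09}.

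Third, suppose that the states of the source commute. In a common eigenbasis, $\rho_s$ is
a probability distribution on strings, which a classical verifier can sample with
exponentially small error. Only the diagonals of the $M_a$ then affect
(\ref{eq:accept}). The system is thus equivalent to a classical two-message system with
private coins, and its language is in AM \cite{Babai85,GS89}. Hence, for
Theorem~\ref{thm:two}, it remains only to construct proof systems for PSPACE from a
noncommuting pair.

\section{Proof systems for the QBF problem from BB84 states}
\label{sec:bb84}

The QBF problem asks whether a formula $Q=Q_1x_1\cdots Q_nx_n\,B(x_1,\dots,x_n)$ is true,
where each $Q_i$ is $\exists$ or $\forall$. It is PSPACE-complete for $B$ in conjunctive
normal form \cite{SM73}. We may also assume that each variable occurs at most three times
in $B$. To arrange this, replace the occurrences of each variable $x_i$ by new, innermost,
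existentially quantified variables $y_1,\dots,y_d$, and add clauses for the implications
$x_i\to y_1\to\cdots\to y_d\to x_i$.

Given an input $x$ for a PSPACE language, the verifier first computes such a formula $Q$.
From now on $Q$ is fixed, and ``polynomial'' bounds are polynomial in $|x|$.

\subsection{A classical protocol for QBF}
\label{sec:classical}

We recall Shen's version \cite{Shen92} of the classical protocol. Let
$N=n+\binom{n+1}{2}$, and let $\F$ be the field with $q=2^k$ elements, where
$6N\le q<12N$. This field can be constructed by exhaustive search, and we identify it
with $\{0,1\}^k$.

Represent the literals $x_i$ and $\neg x_i$ by $x_i$ and $1-x_i$. Let $P_N$ be the product,
over the clauses of $B$, of $1-\prod(1-\text{literal})$. It agrees with $B$ on Boolean
points and has degree at most 3 in each variable. For a polynomial $P$, let $P|_0$ and
$P|_1$ be the results of setting $x_i$ to 0 and 1, and define
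\[
\forall_iP=P|_0\,P|_1,\qquad
\exists_iP=1-(1-P|_0)(1-P|_1),\qquad
L_iP=(1-x_i)P|_0+x_iP|_1 .
\]
Let $O_1,\dots,O_N$ be the list of operators
$Q_1,L_1,\;Q_2,L_1,L_2,\;\dots,\;Q_n,L_1,\dots,L_n$, and put $P_{j-1}=O_jP_j$. The operator
$L_i$ preserves values at Boolean points, makes the degree in $x_i$ at most 1, and raises
no other degree. Quantifiers are therefore applied only to multilinear polynomials. It
follows that every $P_j$ has degree at most 3 in each variable, and that $P_0$ is the truth
value of $Q$.

Fix challenges $r=(r_1,\dots,r_N)\in\F^N$, and set $r_0=0$. Let $i(j)$ be the index of the
variable on which $O_j$ acts. Put $\alpha_0=0\in\F^n$, and obtain $\alpha_j$ from
$\alpha_{j-1}$ by replacing coordinate $i(j)$ with $r_j$. For $j\ge1$, the \emph{correct
polynomial} $c_j$ is the univariate restriction of $P_j$ in which $x_{i(j)}$ is left free
and the other variables are set according to $\alpha_{j-1}$. Let $c_0$ be the constant
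$P_0$. For a univariate polynomial $g$, define $\op_j(g)$ to be
\[
g(0)g(1),\qquad 1-(1-g(0))(1-g(1)),\qquad\text{or}\qquad (1-\xi)g(0)+\xi g(1),
\]
according to whether $O_j$ has type $\forall$, $\exists$, or $L$. Here $\xi$ is coordinate
$i(j)$ of $\alpha_{j-1}$.

Since $c_j(r_j)=P_j(\alpha_j)$, these definitions give the following properties, which are
all that we use.
\begin{enumerate}
\item The constant $c_0$ is 1 if $Q$ is true and 0 otherwise.
\item For $1\le j\le N$, the polynomial $c_j$ has degree at most 3. Both $c_j$ and the map
$\op_j$ depend only on $r_1,\dots,r_{j-1}$.
\item For $1\le j\le N$, we have $\op_j(c_j)=c_{j-1}(r_{j-1})$.
\item Given $Q$ and $r$, the maps $\op_j$ and the value $c_N(r_N)$ are computable in
polynomial time.
\end{enumerate}

\subsection{A tiling problem for QBF}
\label{sec:tiling}

A \emph{Gray code} is a cyclic listing of $\{0,1\}^d$ in which consecutive strings differ in
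one bit. Such a listing exists for every $d\ge2$. Let $h=\lceil\log_2(N+1)\rceil$, and fix a
Gray code for $\{0,1\}^h$, indexed from 0. Put
\[
b=h+8k+1,\qquad \gamma=2^{-b-1},\qquad \X=\F^N\times\{0,1\}^b .
\]
Note that $b=O(\log N)$, so $1/\gamma$ is polynomially bounded.

We read a string $w\in\{0,1\}^b$ as an $h$-bit clock, two polynomials $g_0,g_1$ of degree at
most 3 (with $4k$ bits each), and one spare bit. The \emph{level} $t(w)$ is the index of the
clock in the Gray code. The \emph{current polynomial} $g_w$ is $g_{t(w)\bmod2}$. A string $w$,
or a point $(r,w)\in\X$, is \emph{even} or \emph{odd} according to the Hamming weight of $w$.

The \emph{room} $(r,j,g)$ is the set of points $(r,w)$ with $t(w)=j$ and $g_w=g$. The rooms
partition $\X$. Each is a subcube of dimension $4k+1$, so it has equally many even and odd
points. Fix an odd string $w_{\rm in}$ of level 0 whose current polynomial is the constant 1.
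There are four kinds of \emph{tiles}.
\begin{itemize}
\item An \emph{entrance} is a single point $(r,w_{\rm in})$.
\item An \emph{exit} is a single even point $(r,w)$ with $t(w)=N$ and $g_w(r_N)=c_N(r_N)$.
\item A \emph{domino} is a pair of points in the same room that differ in one bit, neither of
which is an entrance.
\item A \emph{$j$-door}, for $1\le j\le N$, is a set
\[
\{r_1\}\times\cdots\times\{r_{j-1}\}\times\F\times\{r_{j+1}\}\times\cdots\times\{r_N\}\times\{w,w'\}
\]
such that $t(w)=j-1$, $t(w')=j$, the strings $w$ and $w'$ agree outside the clock, $w$ is even,
and $\op_j(g_{w'})=g_w(r_{j-1})$.
\end{itemize}
The last condition does not involve $r_j$, by property 2. In a door, $w$ and $w'$ differ in
exactly one bit, so $w'$ is odd. Every tile is a subcube of $\X=\{0,1\}^{kN+b}$, and by
property 4 the tiles can be recognized in polynomial time.

\begin{lemma}
\label{lem:tiling}
If $Q$ is true, then $\X$ can be partitioned into tiles. If $Q$ is false, then there is a
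function $\varphi:\X\to[-1,1]$ whose average over $\X$ is at least $\gamma$ and whose sum over
every tile is at most 0.
\end{lemma}

\begin{proof}
Suppose that $Q$ is true. For each $r$, select the following tiles:
\begin{itemize}
\item the entrance $(r,w_{\rm in})$, which lies in the room $(r,0,c_0)$ by property 1;
\item one exit in the room $(r,N,c_N)$;
\item for each $j$, the $j$-door $D_j(r)$ through $r$ that has $g_w=c_{j-1}$ and $g_{w'}=c_j$.
\end{itemize}
The door $D_j(r)$ exists by property 3, and it is unique because the spare bit is determined by
the requirement that $w$ be even. By property 2, $D_j(r)$ does not change when $r_j$ changes.
Hence the only selected doors that meet $\{r\}\times\{0,1\}^b$ are $D_1(r),\dots,D_N(r)$.

It follows that the selected tiles are disjoint. They cover exactly one odd and one even point in
each room $(r,j,c_j)$ with $0\le j\le N$, and they cover nothing else. We finish with Gomory's
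argument for the chessboard (see \cite{Honsberger73}). A Gray code arranges the points of a room
in a cycle on which even and odd points alternate. Removing one even and one odd point leaves at
most two paths, each with an even number of points, and these paths split into dominoes. In an
untouched room the whole cycle splits into dominoes.

Now suppose that $Q$ is false. Call a room $(r,j,g)$ \emph{false} if $j\le N$ and
$g(r_j)\ne c_j(r_j)$. Let $\beta_j=(1-3/q)^{N-j}$ for $0\le j\le N$. Since $q\ge6N$, we have
$1/2\le\beta_j\le1$. On a false room of level $j$, let $\varphi$ be $\beta_j$ at even points and
$-\beta_j$ at odd points, except that $\varphi=0$ at entrances. On all other rooms let $\varphi=0$.

The sum of $\varphi$ is 0 over every room that contains no entrance. Each room $(r,0,1)$ is false
by property 1, and the sum over it is $\beta_0$. The average of $\varphi$ over $\X$ is therefore
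$\beta_02^{-b}\ge\gamma$.

The sum of $\varphi$ over an entrance, an exit, or a domino is 0. Consider a $j$-door. Its points
$(r,w')$ are odd and contribute at most 0. Its $q$ points $(r,w)$ lie either all in false rooms or
all in rooms that are not false, because the condition does not involve $r_j$. In the second case
we are done. In the first case, property 3 gives
\[
\op_j(g_{w'})=g_w(r_{j-1})\ne c_{j-1}(r_{j-1})=\op_j(c_j),
\]
so $g_{w'}\ne c_j$. These two polynomials do not depend on $r_j$, and they agree in at most three
places. At least $q-3$ of the points $(r,w')$ therefore lie in false rooms. The sum over the door
is at most $q\beta_{j-1}-(q-3)\beta_j=0$.
\end{proof}

\subsection{The verifier's protocol}

Let $\ell=kN+b$ and $\Sigma=\{0,1,+,-\}$, where $\ket\pm=(\ket0\pm\ket1)/\sqrt2$. For
$a\in\Sigma^\ell$, write $\ket a=\ket{a_1}\cdots\ket{a_\ell}$. Let $T(a)$ be the subcube of $\X$
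in which coordinate $i$ equals $a_i$ if $a_i\in\{0,1\}$ and is free otherwise. Call $a$
\emph{admissible} if $T(a)$ is a tile.

The verifier runs $m$ independent copies of the test in Figure~\ref{fig:bb84} in parallel, and
accepts if all of them accept. The polynomial $m$ is chosen below.

\begin{figure}[!ht]
\divider
\begin{enumerate}
\item Choose $s\in\Sigma^\ell$ uniformly at random, and send $\ket s$.
\item Receive $a\in\Sigma^\ell$. Reject if $a$ is not admissible.
\item Reject if $\{a_i,s_i\}$ equals $\{0,1\}$ or $\{+,-\}$ for some $i$. Otherwise accept.
\end{enumerate}
\divider
\caption{The test that uses BB84 states.}
\label{fig:bb84}
\end{figure}

\subsection{Proof of correctness}
\label{sec:proof}

Suppose first that $Q$ is true, and fix a partition of $\X$ into tiles. For each tile $T$, the
vectors $\ket a$ with $T(a)=T$ form an orthonormal basis of $\mathrm{span}\{\ket z:z\in T\}$.
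Taken over all tiles of the partition, they form an orthonormal basis of the whole space. The honest
prover measures each copy in this basis and reports the outcome $a$. This outcome is admissible, and
it can occur only if $\langle a|s\rangle\ne0$. Step 3 rejects only if $\langle a|s\rangle=0$, so the
verifier always accepts.

Now suppose that $Q$ is false. We look for an operator $Y$ of small trace such that $W_a\preceq Y$ for
all $a$. By (\ref{eq:accept}), no prover can then pass the test with probability above $\Tr Y$. The
following lemma turns an inequality at one vector into an operator inequality. For a positive definite
$\Omega$ and a unit vector $\ket a$, define
\[
\Delta(\Omega,a)=\Omega-\frac{\Omega\proj a\Omega}{\ev a\Omega}
=\Omega^{1/2}(I-\proj u)\Omega^{1/2},
\qquad\text{where }\ \ket u=\frac{\Omega^{1/2}\ket a}{\|\Omega^{1/2}\ket a\|}.
\]

\begin{lemma}
\label{lem:perturb}
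If $-H\Omega\preceq A\preceq H\Omega$ and $\ev aA\le0$, then for every $\epsilon>0$,
\[
A\preceq\epsilon\,\Omega+\frac{H^2}{\epsilon}\,\Delta(\Omega,a).
\]
\end{lemma}

\begin{proof}
Let $A'=\Omega^{-1/2}A\Omega^{-1/2}$, so that $\|A'\|\le H$ and $\ev u{A'}\le0$. Take a unit vector
$\ket v$ and put $d=\sqrt{1-|\langle u|v\rangle|^2}$. The trace norm of $\proj v-\proj u$ is $2d$. Hence
\[
\ev v{A'}\le2Hd\le\epsilon+H^2d^2/\epsilon .
\]
This says that $A'\preceq\epsilon I+(H^2/\epsilon)(I-\proj u)$. Multiply by $\Omega^{1/2}$ on both sides.
\end{proof}

In our test $\Omega=2^{-\ell}I$. Let $a$ be admissible. At position $i$, the three states that pass step 3
have projections summing to $I+\proj{a_i}$. Therefore
\[
W_a=2^{-\ell}\bigotimes_{i=1}^\ell\frac{I+\proj{a_i}}2
\;\preceq\;2^{-\ell}\,\frac{I+\proj a}2
\;=\;\Omega-\tfrac12\Delta(\Omega,a).
\]
The inequality holds because the tensor product has eigenvalue 1 on $\ket a$ and eigenvalues at most $1/2$
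on the orthogonal complement of $\ket a$.

Take $\varphi$ from Lemma~\ref{lem:tiling}, and let $\Phi=2^{-\ell}\sum_{z\in\X}\varphi(z)\proj z$. Then
$-\Omega\preceq\Phi\preceq\Omega$ and $\Tr\Phi\ge\gamma$. Moreover $\ev a\Phi\le0$, since it is a positive
multiple of the sum of $\varphi$ over $T(a)$. Lemma~\ref{lem:perturb}, with $H=1$ and $\epsilon=\gamma/2$,
gives $\Delta(\Omega,a)\succeq\frac\gamma2(\Phi-\frac\gamma2\Omega)$. Consequently
\[
W_a\preceq Y:=\Omega-\frac\gamma4\Big(\Phi-\frac\gamma2\,\Omega\Big),
\qquad \Tr Y\le1-\frac{\gamma^2}8 .
\]
Admissible answers exist, so $Y\succeq0$. The bound therefore also holds for inadmissible answers, which
have $W_a=0$.

To handle the parallel copies we take tensor powers of $Y$. This is a standard use of semidefinite duality
\cite{MS07,MVW12}, and we include the argument.

\begin{lemma}
\label{lem:repeat}
Suppose that a test satisfies $W_a\preceq Y$ for all $a$, where $\Tr Y\le p\le1$. If $m$ independent copies
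are run in parallel against any prover, then all of them accept with probability at most $p^m$. For
$\delta>0$, at least $(p+\delta)m$ of them accept with probability at most $\exp(-2\delta^2m)$.
\end{lemma}

\begin{proof}
Let $\{M_{\bf a}\}$ be the prover's measurement, where ${\bf a}=(a^1,\dots,a^m)$ lists the $m$ answers.
Tensor products preserve the order on positive semidefinite operators. All copies therefore accept with
probability
\[
\sum_{\bf a}\Tr\big(M_{\bf a}(W_{a^1}\otimes\cdots\otimes W_{a^m})\big)\le\Tr Y^{\otimes m}\le p^m .
\]
Similarly, if $S$ is the number of accepting copies and $\theta\ge0$, then
\[
\E\big[e^{\theta S}\big]
=\sum_{\bf a}\Tr\Big(M_{\bf a}\bigotimes_{i=1}^m\big(\Omega+(e^\theta-1)W_{a^i}\big)\Big)
\le\big(1+(e^\theta-1)p\big)^m .
\]
The right side is at most $\exp(\theta pm+\theta^2m/8)$ by Hoeffding's lemma \cite{Hoeffding63}. Apply Markov's
inequality with $\theta=4\delta$.
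\end{proof}

With $m=\lceil8|x|/\gamma^2\rceil$, the verifier accepts a false formula with probability at most
$(1-\gamma^2/8)^m\le2^{-|x|}$. This proves Theorem~\ref{thm:bb84}.

\section{Proof systems for the QBF problem from two noncommuting states}
\label{sec:two}

Fix noncommuting states $\rho_0,\rho_1$. Constants in this section may depend on them. We keep the tiling
problem of Section~\ref{sec:tiling}, including $N$, $q$, $b$, and $\gamma$.

\subsection{Two bases and a code}
\label{sec:prelim}

Since $\rho_0$ and $\rho_1$ do not commute, their Bloch vectors are linearly independent. Choose the $Z$ axis
along their difference, and the $X$ axis along their common component orthogonal to it. In the corresponding
basis $\ket0,\ket1$, with Pauli matrices $X$ and $Z$,
\[
\rho_0=\tfrac12(I+\mu X+\zeta_0Z),\qquad\rho_1=\tfrac12(I+\mu X+\zeta_1Z),
\]
where $0<\mu<1$ and $\zeta_0>\zeta_1$. The real span of $\rho_0$ and $\rho_1$ is that of $I+\mu X$ and $Z$.

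Let $\mu'=\sqrt{1-\mu^2/4}$. \emph{Throughout this section, $\ket+$ and $\ket-$ denote the eigenvectors of
$\frac\mu2X+\mu'Z$ with eigenvalues $+1$ and $-1$.} For $u\in\Sigma$ put $\Pi_u=I-\proj u$ and $\chi_u=\ev uX$.
Thus $\chi_0=\chi_1=0$ and $\chi_\pm=\pm\mu/2$. Set $\kappa_u=2\mu/(\mu+\chi_u)$, and note that $\kappa_u\ge1$.

In $I-\kappa_u\Pi_u$, the coefficient of $I$ is $1-\kappa_u/2$, and the coefficient of $X$ is
$\kappa_u\chi_u/2=\mu(1-\kappa_u/2)$. There is no component along the third Pauli matrix. This operator
therefore lies in the span of $\rho_0$ and $\rho_1$, so there are real constants $\eta_u(0),\eta_u(1)$ with
\begin{equation}
\label{eq:score}
\eta_u(0)\rho_0+\eta_u(1)\rho_1=I-\kappa_u\Pi_u .
\end{equation}
These constants are computable in polynomial time. They will be the scores for reporting the outcome $u$.

The verifier will flip each of its labels with probability $1/4$, which produces the states
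\[
\sigma_0=\tfrac34\rho_0+\tfrac14\rho_1,\qquad\sigma_1=\tfrac14\rho_0+\tfrac34\rho_1 .
\]
Both are positive definite. Fix a rational $\lambda\in(0,1)$ with $\sigma_0,\sigma_1\succeq\lambda I$. Since
$\zeta_0>\zeta_1$, we may also fix rationals $\theta_0$ and $\delta_0>0$ such that
$\ev1{\sigma_0}\le\theta_0-\delta_0$ and $\ev1{\sigma_1}\ge\theta_0+\delta_0$.

Choose an integer $K=O(\log N)$ satisfying
\begin{equation}
\label{eq:K}
K\ge b,\qquad K\ge8\ln q,\qquad Nq\exp(-\delta_0^2K/2)\le\gamma\lambda^b/4 .
\end{equation}
By Hoeffding's inequality, a Hamming ball of radius $K/4$ contains at most an $\exp(-K/8)\le1/q$ fraction of
$\{0,1\}^K$. A greedy search therefore finds, in polynomial time, a code $\Enc:\F\to\{0,1\}^K$ with minimum
distance greater than $K/4$. For $z\in\{0,1\}^K$, let $\Dec(z)$ be the first $v\in\F$ that maximizes
$\sum_i\Enc(v)_i(z_i-\theta_0)$. Define
\[
\tau(v)=\bigotimes_{i=1}^K\sigma_{\Enc(v)_i},\qquad \bar\tau=\frac1q\sum_{v\in\F}\tau(v).
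\]

Suppose that $z$ is obtained by measuring $\tau(v)$ in the standard basis, and let $v'\ne v$. The decoder's sum
for $v$ minus its sum for $v'$ consists of more than $K/4$ independent terms. Each term ranges over an interval
of length 1 and has mean at least $\delta_0$. Hoeffding's inequality and a union bound over $v'$ give
\begin{equation}
\label{eq:decode}
\Pr[\Dec(z)\ne v]\le q\exp(-\delta_0^2K/2)\le\frac{\gamma\lambda^b}{4N}.
\end{equation}

\subsection{The verifier's protocol}

The test uses $\ell=KN+b$ qubits, divided into $N$ blocks of length $K$ and a last block of length $b$. Write an
answer $a\in\Sigma^\ell$ in blocks as $(a^{(1)},\dots,a^{(N+1)})$. Suppose that each of the first $N$ blocks lies
in $\{0,1\}^K$ or in $\{+,-\}^K$. We then define
\[
T(a)=A_1\times\cdots\times A_N\times C\subseteq\X
\]
as follows. If $a^{(j)}\in\{0,1\}^K$, then $A_j=\{\Dec(a^{(j)})\}$ and we call $j$ \emph{fixed}. Otherwise $A_j=\F$
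and we call $j$ \emph{free}. The set $C$ is the subcube of $\{0,1\}^b$ described by $a^{(N+1)}$, with $+$ and $-$
marking its free coordinates. The answer $a$ is \emph{admissible} if $T(a)$ is defined and is a tile. It
\emph{misreads} $r\in\F^N$ if $r\notin A_1\times\cdots\times A_N$.

Fix an integer $\nu\ge2/\mu$, and set
\[
H=9(\nu/\lambda)^{2K+b},\qquad G=\frac{8H^2}{\gamma\lambda^K}.
\]
These numbers are polynomially bounded, because $K$ and $b$ are $O(\log N)$. The test appears in
Figure~\ref{fig:two}. In it, $U$ is a polynomially bounded integer chosen so that $|\Gamma|\le U$ always holds.

\begin{figure}[!ht]
\divider
\begin{enumerate}
\item Choose $r\in\F^N$ uniformly at random. Obtain $s\in\{0,1\}^\ell$ from the string
$\Enc(r_1)\cdots\Enc(r_N)\,0^b$ by flipping each bit independently with probability $1/4$. Let $\pi_i=1/4$ if bit
$i$ was flipped, and $\pi_i=3/4$ otherwise. Send $\rho_s$.
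\item Receive $a\in\Sigma^\ell$. Reject if $a$ is not admissible.
\item Compute the penalty
\[
\Gamma=G\Big(2\ell-\sum_{i=1}^\ell\frac{\eta_{a_i}(s_i)}{\pi_i}\Big)
+\lambda^{-b}\,\mathbf 1[a\text{ misreads }r],
\]
and accept with probability $\frac12-\frac{\Gamma}{2U}$.
\end{enumerate}
\divider
\caption{The test that uses two noncommuting states.}
\label{fig:two}
\end{figure}

The verifier runs $m$ independent copies of this test in parallel. It accepts if at least
$\big(\frac12-\frac{3\gamma}{16U}\big)m$ of them accept. We treat the probability in step 3 as exact, and account
for rounding at the end.

\subsection{Proof of correctness}

We begin by computing the operators $W_a$. Given $r$, the state sent is
$\rho(r)=\tau(r_1)\otimes\cdots\otimes\tau(r_N)\otimes\sigma_0^{\otimes b}$. Hence
\[
\Omega=\Omega_1\otimes\cdots\otimes\Omega_{N+1},\qquad
\Omega_1=\cdots=\Omega_N=\bar\tau,\qquad\Omega_{N+1}=\sigma_0^{\otimes b}.
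\]
Let $\Tr_i$ denote the partial trace over qubit $i$, and write $[A]_i$ for a one-qubit operator $A$ placed on
qubit $i$. For admissible $a$, define
\[
J=2\ell\,\Omega-\sum_{i=1}^\ell[I]_i\otimes\Tr_i\Omega,\qquad
D_a=\sum_{i=1}^\ell\kappa_{a_i}[\Pi_{a_i}]_i\otimes\Tr_i\Omega,\qquad
E_a=\E_r\big[\mathbf 1[a\text{ misreads }r]\,\rho(r)\big].
\]
The operator $J$ does not depend on $a$, and $\Tr J=0$. Also $\ev a{D_a}=0$ and $0\preceq E_a\preceq\Omega$.

Given $r$, the bits of $s$ are independent, and $\pi_i$ is the probability of the value taken by $s_i$. So
(\ref{eq:score}) gives
\[
\E\Big[\frac{\eta_{a_i}(s_i)}{\pi_i}\,\rho_s\Big]=[I-\kappa_{a_i}\Pi_{a_i}]_i\otimes\Tr_i\Omega .
\]
For admissible $a$ we conclude that
\begin{equation}
\label{eq:W}
W_a=\frac12\,\Omega-\frac1{2U}\big(GJ+GD_a+\lambda^{-b}E_a\big).
\end{equation}

\paragraph{Completeness.}
Suppose that $Q$ is true, and fix a partition of $\X$ into tiles. Say that a string in $\{0,1\}^\ell$
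\emph{decodes} to the point of $\X$ obtained by applying $\Dec$ to each of its first $N$ blocks. For a tile $T$,
the vectors $\ket a$ with $T(a)=T$ form an orthonormal basis of the span of those $\ket z$ for which $z$ decodes
into $T$. As before, the partition yields an orthonormal basis of the whole space. The honest prover measures in
this basis and reports the outcome.

The tile $T(a)$ is then distributed as if the prover had measured every qubit in the standard basis, decoded the
result, and selected the tile containing that point. If all $N$ blocks decode correctly, this tile contains a point
$(r,w)$, and $r$ is not misread. By (\ref{eq:decode}), the probability of misreading is therefore
$\sum_a\ev a{E_a}\le\gamma\lambda^b/4$, where the sum is over the prover's basis. Since $\Tr J=0$ and
$\ev a{D_a}=0$, equation (\ref{eq:W}) shows that
\begin{equation}
\label{eq:yes}
\Pr[\text{the test accepts}]\ge\frac12-\frac{\gamma}{8U}.
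\end{equation}

\paragraph{Soundness.}
Suppose that $Q$ is false. We will apply Lemma~\ref{lem:perturb} again, and this takes two preparations. The first
shows that the scores control the distance from the reported state.

\begin{lemma}
\label{lem:D}
For every admissible $a$, we have $\Delta(\Omega,a)\preceq\lambda^{-K}D_a$.
\end{lemma}

\begin{proof}
Both $\Omega$ and $\ket a$ are products over the blocks, so the vector $\ket u$ in the definition of
$\Delta(\Omega,a)$ is a product too. For commuting projections $R_j$ we have $I-\prod_jR_j\preceq\sum_j(I-R_j)$.
Hence
\[
\Delta(\Omega,a)\preceq\sum_{j=1}^{N+1}\Delta(\Omega_j,a^{(j)})\otimes\bigotimes_{j'\ne j}\Omega_{j'} .
\]
The operator $\Delta(\Omega_j,a^{(j)})$ lies between 0 and $I$, and it annihilates $\ket{a^{(j)}}$. With sums over the
qubits $i$ of block $j$, it follows that
\[
\Delta(\Omega_j,a^{(j)})\preceq I-\proj{a^{(j)}}
\preceq\sum_i[\Pi_{a_i}]_i\otimes I
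\preceq\lambda^{-K}\sum_i\kappa_{a_i}[\Pi_{a_i}]_i\otimes\Tr_i\Omega_j .
\]
The last step uses $\kappa_{a_i}\ge1$ and $\Tr_i\Omega_j\succeq\lambda^KI$. The latter holds because $\Tr_i\Omega_j$ is
a mixture of products of fewer than $K$ of the states $\sigma_0,\sigma_1$. Substituting into the first display proves
the lemma.
\end{proof}

The second preparation replaces the diagonal operator $\Phi$ of Section~\ref{sec:proof}. That operator is no longer
suitable, because $\Omega$ is now far from a multiple of the identity and $\ket\pm$ are no longer unbiased. For each
$w$ we will correct for this on only $O(\log N)$ qubits, so that the cost is polynomial.

\begin{lemma}
\label{lem:Phi}
There is a Hermitian operator $\Phi$ such that $\Tr\Phi\ge\gamma$, $-H\Omega\preceq\Phi\preceq H\Omega$, and
$\ev a\Phi\le\lambda^{-b}\ev a{E_a}$ for every admissible $a$.
\end{lemma}

\begin{proof}
Let $Z'=Z-(2\mu'/\mu)X$. Then $\|Z'\|=2/\mu$ and $\ev\pm{Z'}=0$. Define a linear map on $2\times2$ matrices by
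\[
\Lambda(A)=\tfrac12\big(\Tr(A)\,I+\Tr(AZ)\,Z'\big).
\]
This map preserves the trace and the diagonal entries $\ev0A$ and $\ev1A$, and it satisfies
$\ev\pm{\Lambda(A)}=\frac12\Tr A$. If $A$ is a density matrix, then $\Lambda(A)$ is Hermitian and
$\|\Lambda(A)\|\le\frac12(1+2/\mu)\le\nu$.

For $v\in\F$, put $\tilde\tau(v)=\bar\tau+\Lambda^{\otimes K}(\tau(v)-\bar\tau)$. This operator has trace 1 and norm at
most $3\nu^K$. Since $\tau(v)-\bar\tau$ has trace 0,
\begin{equation}
\label{eq:tilde}
\ev y{\tilde\tau(v)}=
\begin{cases}
\ev y{\tau(v)}&\text{if }y\in\{0,1\}^K,\\
\ev y{\bar\tau}&\text{if }y\in\{+,-\}^K .
\end{cases}
\end{equation}
For $(r,w)\in\X$, define
\[
\Theta(r,w)=\Theta_1\otimes\cdots\otimes\Theta_N\otimes\Lambda^{\otimes b}(\proj w),
\qquad
\Theta_j=
\begin{cases}
\tilde\tau(r_j)&\text{if }j\in\{t(w),\,t(w)+1\},\\
\tau(r_j)&\text{otherwise.}
\end{cases}
\]
Take $\varphi$ from Lemma~\ref{lem:tiling}, and let $\Phi$ be the average of $\varphi(r,w)\Theta(r,w)$ over $\X$. Every
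$\Theta(r,w)$ has trace 1, so $\Tr\Phi\ge\gamma$.

Next we bound $\Phi$ in terms of $\Omega$. Fix $w$, and call a block \emph{special} if it is the last block or if its
index is $t(w)$ or $t(w)+1$ and lies in $\{1,\dots,N\}$. The special blocks contain at most $2K+b$ qubits. The factor of
$\Theta(r,w)$ on them has norm at most $9\nu^{2K+b}$, and the remaining factor is positive semidefinite. Hence
\[
\pm\varphi(r,w)\Theta(r,w)\preceq9\nu^{2K+b}\;I\otimes\bigotimes_{j\text{ not special}}\tau(r_j).
\]
Averaging over $r$ replaces each $\tau(r_j)$ by $\Omega_j$. On the special blocks, the identity is at most
$\lambda^{-(2K+b)}$ times the product of their $\Omega_j$. The average of the right side is thus at most $H\Omega$.
Averaging over $w$ gives $\pm\Phi\preceq H\Omega$.

Finally, let $a$ be admissible, with $T(a)=A_1\times\cdots\times A_N\times C$. Define
\[
f(r)=\prod_{j\text{ fixed}}\ev{a^{(j)}}{\tau(r_j)}\ \prod_{j\text{ free}}\ev{a^{(j)}}{\bar\tau}\;\ge\;0 .
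\]
The last block contributes the factor $\mathbf 1[w\in C]/|C|$ to $\ev a{\Theta(r,w)}$. If some $j$ is free, then $T(a)$
is a $j$-door. In that case every $w\in C$ has level $j-1$ or $j$, so $\Theta_j=\tilde\tau(r_j)$. By (\ref{eq:tilde}) we
obtain, in all cases,
\[
\ev a{\Theta(r,w)}=f(r)\,\frac{\mathbf 1[w\in C]}{|C|},
\qquad\text{and so}\qquad
\ev a\Phi=2^{-b}\,\E_r\Big[f(r)\,\frac1{|C|}\sum_{w\in C}\varphi(r,w)\Big].
\]
The function $f$ is constant on $A_1\times\cdots\times A_N$. The values of $r$ in this set therefore contribute a
nonnegative multiple of the sum of $\varphi$ over the tile $T(a)$, and this is at most 0. All other values of $r$ are
misread. Since $\varphi\le1$,
\[
\ev a\Phi\le\E_r\big[\mathbf 1[a\text{ misreads }r]\,f(r)\big].
\]
Whether $a$ misreads $r$ does not depend on the free coordinates of $r$. Averaging over those coordinates first gives
\[
\ev a{E_a}=\E_r\big[\mathbf 1[a\text{ misreads }r]\,f(r)\big]\cdot\ev{a^{(N+1)}}{\sigma_0^{\otimes b}} .
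\]
The last factor is at least $\lambda^b$, and the third claim follows.
\end{proof}

Now let $a$ be admissible, and put $A=\Phi-\lambda^{-b}E_a$. By Lemma~\ref{lem:Phi} we have $\ev aA\le0$. Since
$\lambda^{-b}\le H$, we also have $-2H\Omega\preceq A\preceq2H\Omega$. Lemma~\ref{lem:perturb} with
$\epsilon=\gamma/2$, followed by Lemma~\ref{lem:D}, yields
\[
\Phi-\lambda^{-b}E_a\preceq\frac\gamma2\,\Omega+\frac{8H^2}\gamma\,\Delta(\Omega,a)
\preceq\frac\gamma2\,\Omega+GD_a .
\]
Combining this with (\ref{eq:W}), we get
\begin{equation}
\label{eq:no}
W_a\preceq Y:=\frac12\,\Omega-\frac1{2U}\Big(GJ+\Phi-\frac\gamma2\,\Omega\Big),
\qquad\Tr Y\le\frac12-\frac\gamma{4U}.
\end{equation}
Admissible answers exist, for instance those that describe an entrance. So $Y\succeq0$, and (\ref{eq:no}) holds for
inadmissible answers as well.

The verifier's threshold is at distance $\delta=\gamma/(16U)$ from the bounds in (\ref{eq:yes}) and (\ref{eq:no}). Take
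$m=\lceil(|x|+1)/\delta^2\rceil$, which is polynomially bounded. If $Q$ is true, the honest prover treats the copies
independently, and Hoeffding's inequality bounds the probability of rejection by $\exp(-2\delta^2m)\le2^{-|x|-1}$. If $Q$
is false, Lemma~\ref{lem:repeat} gives the same bound on the probability of acceptance.

In polynomial time the verifier can realize each probability in step 3 to within $2^{-|x|-1}/m$. This changes the overall
probability of acceptance by at most $2^{-|x|-1}$, so the total error is at most $2^{-|x|}$. Together with the remarks in
Section~\ref{sec:def}, this proves Theorem~\ref{thm:two}.

\section{Conclusions and Open Problems}
\label{sec:end}

A classical verifier that can emit two noncommuting qubit states needs only one question and one classical answer to verify
any language in PSPACE. With random BB84 states it can do so with perfect completeness. The polynomials in our bounds are
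large, and we have not tried to reduce them.

Several questions remain. Does Theorem~\ref{thm:two} hold for every pair of noncommuting mixed states in a fixed dimension
greater than two? Our scores rely on knowing the two states accurately; what can be verified if the source is known only up to
a constant error that the prover controls? Finally, although the honest prover's basis consists of product states, we implement
the measurement as a joint operation on many qubits. Is there a proof system for PSPACE, sound against all provers, in which the
honest prover adaptively measures one qubit at a time?

\begin{thebibliography}{99}

\bibitem{Babai85}
L.~Babai. Trading group theory for randomness. In \emph{Proc.\ 17th STOC}, 1985.

\bibitem{B92}
C.~H. Bennett. Quantum cryptography using any two nonorthogonal states. \emph{Physical Review Letters} 68, 1992.

\bibitem{BB84}
C.~H. Bennett and G.~Brassard. Quantum cryptography: public key distribution and coin tossing. In \emph{Proc.\ IEEE
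International Conference on Computers, Systems and Signal Processing}, 1984.

\bibitem{BDF+99}
C.~H. Bennett, D.~P. DiVincenzo, C.~A. Fuchs, T.~Mor, E.~Rains, P.~W. Shor, J.~A. Smolin, and W.~K. Wootters. Quantum
nonlocality without entanglement. \emph{Physical Review A} 59, 1999.

\bibitem{BI20}
A.~Broadbent and R.~Islam. Quantum encryption with certified deletion. In \emph{Proc.\ TCC}, 2020.

\bibitem{GMR89}
S.~Goldwasser, S.~Micali, and C.~Rackoff. The knowledge complexity of interactive proof systems. \emph{SIAM Journal on
Computing} 18, 1989.

\bibitem{GS89}
S.~Goldwasser and M.~Sipser. Private coins versus public coins in interactive proof systems. In \emph{Randomness and
Computation}, JAI Press, 1989.

\bibitem{Hoeffding63}
W.~Hoeffding. Probability inequalities for sums of bounded random variables. \emph{Journal of the American Statistical
Association} 58, 1963.

\bibitem{Honsberger73}
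R.~Honsberger. \emph{Mathematical Gems I}. Mathematical Association of America, 1973.

\bibitem{JJUW11}
R.~Jain, Z.~Ji, S.~Upadhyay, and J.~Watrous. QIP = PSPACE. \emph{Journal of the ACM} 58, 2011.

\bibitem{JUW09}
R.~Jain, S.~Upadhyay, and J.~Watrous. Two-message quantum interactive proofs are in PSPACE. In \emph{Proc.\ 50th FOCS}, 2009.

\bibitem{KW00}
A.~Kitaev and J.~Watrous. Parallelization, amplification, and exponential time simulation of quantum interactive proof
systems. In \emph{Proc.\ 32nd STOC}, 2000.

\bibitem{KLN19}
H.~Kobayashi, F.~Le~Gall, and H.~Nishimura. Generalized quantum Arthur--Merlin games. \emph{SIAM Journal on Computing} 48, 2019.

\bibitem{Liu26}
Y.~Liu. Two messages suffice for quantum interactive proof systems. arXiv:2611.31236, 2026.

\bibitem{LFKN92}
C.~Lund, L.~Fortnow, H.~Karloff, and N.~Nisan. Algebraic methods for interactive proof systems. \emph{Journal of the ACM} 39, 1992.

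\bibitem{MW05}
C.~Marriott and J.~Watrous. Quantum Arthur--Merlin games. \emph{Computational Complexity} 14, 2005.

\bibitem{MS07}
R.~Mittal and M.~Szegedy. Product rules in semidefinite programming. In \emph{Proc.\ FCT}, 2007.

\bibitem{MVW12}
A.~Molina, T.~Vidick, and J.~Watrous. Optimal counterfeiting attacks and generalizations for Wiesner's quantum money. In
\emph{Proc.\ TQC}, 2012.

\bibitem{Morimae20}
T.~Morimae. Information-theoretically-sound non-interactive classical verification of quantum computing with trusted center.
arXiv:2003.10712, 2020.

\bibitem{Shamir92}
A.~Shamir. IP = PSPACE. \emph{Journal of the ACM} 39, 1992.

\bibitem{Shen92}
A.~Shen. IP = PSPACE: simplified proof. \emph{Journal of the ACM} 39, 1992.

\bibitem{SM73}
L.~Stockmeyer and A.~Meyer. Word problems requiring exponential time. In \emph{Proc.\ 5th STOC}, 1973.

\bibitem{Watrous99}
J.~Watrous. PSPACE has 2-round quantum interactive proof systems. arXiv preprint, 1999. Journal version: PSPACE has
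constant-round quantum interactive proof systems, \emph{Theoretical Computer Science} 292, 2003.

\end{thebibliography}

\end{document}
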